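\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathfrak l}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\vx}{\vec x}
\newcommand{\vy}{\vec y}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

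\title{Beam propagation in power-law random media\\ without the paraxial approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a high-frequency beam in a three-dimensional random medium with power spectrum $|\vec\kappa|^{-2-\alpha}$. For the paraxial equation, with $\alpha\in(0,1)$ and a fixed inner scale, Borcea, Garnier and S{\o}lna showed that the beam seen in its random travel time frame converges in law to the solution of an It\^o-Schr\"odinger equation. We prove that in a Gaussian medium this limit holds for the outgoing solution of the Helmholtz equation itself, for every $\alpha\in(0,2)$, and uniformly in the inner and outer scales, which may be zero and infinite. The approximation is strong, with an explicit power rate. In the regime of the earlier work the rate is optimal up to logarithms. We also show that the travel time and the wave become independent, and we derive the limit for bounded non-Gaussian media with long-range correlations. The fine scales of the medium are controlled by combining a Morawetz estimate with the noncommutative Khintchine inequality.
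\end{abstract}

\noindent\textbf{Key words.} Helmholtz equation, It\^o-Schr\"odinger equation, turbulence, long-range correlations.

\noindent\textbf{AMS subject classifications.} 35J05, 35R60, 60H15, 60F17.

\section{Introduction}
The It\^o-Schr\"odinger equation is the standard model for a laser beam in the turbulent atmosphere. It is usually reached in two steps. Backscattering is dropped from the Helmholtz equation, which gives the paraxial equation, and the medium is then replaced by a white noise in range. We justify both steps at once for a wave speed $c$ given by $c_o^2/c^2=1+\mu$, where $\mu$ has the power spectral density
\begin{equation}\label{psd}
\bS(\vec\kappa)=\chi_\alpha\,|\vec\kappa|^{-2-\alpha}\,\mathbf 1_{(L_o^{-1},\,l_o^{-1})}(|\vec\kappa|),\qquad 0<\alpha<2,\quad 0\le l_o<L_o\le\infty .
\end{equation}
Here $l_o$ and $L_o$ are the inner and outer scales. Kolmogorov turbulence has $\alpha=5/3$. If $\alpha<1$ and $L_o=\infty$, the medium has long-range correlations.

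The closest work is that of Borcea, Garnier and S{\o}lna \cite{BGS}, whose scaling we adopt. They start from the paraxial equation, with $\alpha\in(0,1)$, $L_o=\infty$ and $l_o>0$ fixed. They show that the travel time along the axis converges to a fractional Brownian motion, and that the wave, once the corresponding phase is removed, converges in law to the solution of an It\^o-Schr\"odinger equation. Their proof builds on Fannjiang and S{\o}lna \cite{FS}, who take the white-noise limit of the paraxial equation at fixed $l_o$ and $L_o$. The cutoffs are removed in \cite{FS} afterwards, in the limit model, and the threshold $\alpha<2$ appears there. Bal and Nair \cite{BN} compare the moments of the paraxial and It\^o-Schr\"odinger solutions quantitatively, for smooth Gaussian media with short-range correlations.

Less is known when the starting point is the wave equation. Layered media are treated in \cite{BCF}. Garnier and S{\o}lna \cite{GS} obtain convergence in law for a three-dimensional slab with a single correlation length, under a strong mixing assumption that excludes long-range correlations. Gomez and Pinaud \cite{GP} consider anisotropic media with long-range dependence in range, where the limit has a fractional noise. These results do not cover the long-range isotropic medium of \cite{BGS}, or a medium with structure on all scales from the wavelength to the range.

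Our main result, Theorem \ref{thm:main}, goes beyond \cite{BGS} in four ways.
\begin{enumerate}
\item It concerns the outgoing Helmholtz solution. No forward scattering assumption is made.
\item It holds for all $\alpha\in(0,2)$. This is exactly the range in which the limiting noise exists without cutoffs.
\item It is uniform in $l_o$ and $L_o$. These may depend on the small parameter in any way, and $l_o=0$, $L_o=\infty$ is allowed.
\item It is a mean square estimate on a common probability space, with a rate. For $\alpha\le1$ and fixed $l_o>0$, no coupling gives a better power (Proposition \ref{prop:opt}).
\end{enumerate}
The theorem is for Gaussian media. Bounded functions of a Gaussian field, the type of model used in \cite{BGS}, are treated without a rate in Theorem \ref{thm:ng}.

The proof splits the medium into a smooth part and a rough part. The smooth part does not trap rays, so the Morawetz multiplier method \cite{PV} bounds its resolvent. In this part we build an approximate Helmholtz solution directly from the It\^o-Schr\"odinger solution, by a change of phase of the type introduced by Doss \cite{Doss} and Sussmann \cite{Su}. The rough part may not even be a function, but it is small as an operator between spaces adapted to the smooth part. The use of the noncommutative Khintchine inequality for such a bound follows Black, Drogin and Hern\'andez \cite{BDH}, who applied it to the Dyson series around the free Schr\"odinger evolution. Related random cancellations are used in \cite{Bo,CM}. Here the reference operator is itself random and is not a small perturbation of the free one.

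Section \ref{sec:form} sets up the problem. Section \ref{sec:asym} states the main theorem and deduces it from four estimates. Section \ref{sec:app} treats independence, optimality and non-Gaussian media, and section \ref{sec:sum} is a summary. The estimates are proved in the appendices.

\section{Mathematical formulation}\label{sec:form}
\subsection{Scaling and the Helmholtz equation}
Write $\vx=(x,z)\in\RR^2\times\RR$. For a small $\eps>0$ put
\[
\delta=\eps^2,\qquad h=\eps^4,\qquad \lo=|\log\eps|,\qquad X=x/\delta .
\]
As in \cite{BGS}, the range is of order one, the beam width is of order $\delta$, the frequency is $\Omega/h$, and the fluctuations are $\mu^\eps(\vx)=\eps^3\mu(\vx/\delta)$. We set $V=\mu^\eps/h$ and let $k=\Omega/c_o$ vary in a fixed band $[k_-,k_+]\subset(0,\infty)$.

We observe the wave for $0\le z\le Z$. To impose a radiation condition we truncate the medium, as proposed in \cite{BGS}. Fix $\rho\in C_c^\infty(\RR^3;[0,1])$, supported in the ball $B_R=\{|\vx|<R\}$ and equal to one on $\{0\}\times[0,Z]$. The time-harmonic wave is $c_ohU/2$, where
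\begin{equation}\label{helm}
\cH U:=-h\Delta U-k^2h^{-1}U-k^2\rho VU=f_{\rm s},\qquad f_{\rm s}=-2ikF(X)\,\delta_0(z).
\end{equation}
Here $\delta_0$ is the Dirac mass. The source profile $F$ is smooth and supported in $|X|\le M_0$, with $M_0\ge1$. It may depend measurably on $k$, with each derivative bounded uniformly. An \emph{outgoing solution} is a solution in $H^1_{\rm loc}(\RR^3)$ that satisfies the Sommerfeld condition. We have
\begin{equation}\label{env}
\cH(e^{ikz/h}\varphi)=-e^{ikz/h}\big(h\partial_z^2+2ik\partial_z+\Delta_X+k^2\rho V\big)\varphi ,
\end{equation}
and the paraxial approximation consists in dropping $h\partial_z^2$.

Functions on $\RR^3$ are regarded as functions of $(x,z)$ or of $(X,z)$. The operators $\nabla$ and $\Delta$ without a subscript act on $\vx$. The norm $\|\cdot\|$ is that of $L^2(dX)$ in the plane and of $L^2(dX\,dz)$ in space. We put $\|f\|_{H^1_h}^2=\|f\|^2+\|h\nabla f\|^2$, with dual space $H_h^{-1}$. Constants $C$ do not depend on $\eps$, $k$, $l_o$ or $L_o$.

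\subsection{The random medium}
Except in section \ref{sec:ng}, the medium is Gaussian. Let $\cN$ be the Fourier transform of a real white noise on $\RR^2\times\RR$, with $\EE|\cN(d\kappa,d\lambda)|^2=(2\pi)^{-3}d\kappa\,d\lambda$. Then
\begin{equation}\label{V}
V(X,z)=\int\big(e^{i(\kappa\cdot X+\lambda z)}-\mathfrak p\big)\,\bS(\kappa,\delta\lambda)^{1/2}\,\cN(d\kappa,d\lambda),
\end{equation}
where $\mathfrak p=1$ if $\alpha\ge1$ and $|(\kappa,\delta\lambda)|<\delta$, and $\mathfrak p=0$ otherwise. If $\alpha<1$, or if $L_o\le1/\delta$, this is the stationary field with spectrum \eqref{psd}. In the remaining case the modes longer than the range add a constant to $\mu$ whose variance diverges with $L_o$. The term $\mathfrak p$ removes this constant.

In terms of $\xi=(\kappa/\delta,\lambda)$, the variable dual to $\vx$, the spectral density of $V$ is
\begin{equation}\label{macro}
\chi_\alpha\,\delta^{-\alpha}|\xi|^{-2-\alpha},\qquad (\delta L_o)^{-1}<|\xi|<(\delta l_o)^{-1}.
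\end{equation}
If $l_o=0$ and $\alpha\le1$, then $V$ is only a distribution. Appendix \ref{ap:rough} shows that $\rho V$ still maps $H^1$ to $H^{-1}$ almost surely, so \eqref{helm} makes sense.

\section{Asymptotic analysis}\label{sec:asym}
\subsection{The travel time}
The fluctuation of the travel time along the axis is $h\cZ^\eps/c_o$ to first order, where
\[
\cZ^\eps(z)=\frac12\int_0^zV(0,t)\,dt .
\]
For $b\ge\delta$, let $\cZ'$ be the contribution to $\cZ^\eps$ of any symmetric set of modes contained in $\{|(\kappa,\delta\lambda)|>b\}$. For every $t$, the integral of $\bS(\kappa,t)$ over $\{\kappa:|(\kappa,t)|>b\}$ is at most $Cb^{-\alpha}$. Plancherel's formula in $\lambda$ and Kolmogorov's criterion therefore give
\begin{equation}\label{Zhi}
\EE|\cZ'(z)-\cZ'(z')|^2\le Cb^{-\alpha}|z-z'|,\qquad \EE\sup_{0\le z\le Z}|\cZ'(z)|^2\le Cb^{-\alpha}.
\end{equation}
In particular $\cZ^\eps$ is well defined when $l_o=0$.

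\begin{prop}\label{prop:tt}
Suppose that $\delta l_o\to0$ and $\delta L_o\to\mathcal L\in[0,\infty]$. Then $\eps^\alpha\cZ^\eps$ converges in law in $C([0,Z])$ to
\begin{equation}\label{B}
\cB(z)=\frac{\sqrt{\chi_\alpha}}2\int_{|\xi|>1/\mathcal L}\Big(\frac{e^{i\xi_3z}-1}{i\xi_3}-z\mathbf 1_{\{\alpha\ge1,\ |\xi|<1\}}\Big)|\xi|^{-1-\alpha/2}\,\cN(d\xi).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{macro}, $\eps^\alpha\cZ^\eps$ has the law of \eqref{B} with the domain of integration given in \eqref{macro}. The covariances converge by dominated convergence. The modes $|\xi|>1$ contribute at most $C|z-z'|$ to the variance of an increment, by \eqref{Zhi}, and the others contribute at most $C|z-z'|^2$. This gives tightness.
\end{proof}

For $\mathcal L=\infty$ and $\alpha<1$, $\cB$ is the fractional Brownian motion of Hurst index $(1+\alpha)/2$ found in \cite{BGS}. For $\mathcal L=\infty$ and $\alpha>1$, $\cB'-\cB'(0)$ is a multiple of a fractional Brownian motion of index $(\alpha-1)/2$.

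\subsection{The limit equation}
Let $s$ be a symmetric measure on $\RR^2\setminus\{0\}$ with $\int\min(1,|\kappa|^2)\,ds\le C$. Let $W(X,z)$, $z\in\RR$, be a two-sided Brownian field with
\[
\EE[W(X,z)W(X',z')]=\min(z,z')\int(e^{i\kappa\cdot X}-1)(e^{-i\kappa\cdot X'}-1)\,s(d\kappa),\qquad z,z'\ge0 .
\]
The It\^o-Schr\"odinger equation, in Stratonovich form, is
\begin{equation}\label{IS}
d\psi=\frac i{2k}\Delta_X\psi\,dz+\frac{ik}2\,\psi\circ dW,\qquad\psi(\cdot,0)=F .
\end{equation}
For the medium \eqref{V} we construct $W$ from the same noise as $V$:
\begin{equation}\label{W}
W(X,z)=\int(e^{i\kappa\cdot X}-1)\frac{e^{i\lambda z}-1}{i\lambda}\,\bS(\kappa,0)^{1/2}\,\cN(d\kappa,d\lambda).
\end{equation}
Then $s(d\kappa)=(2\pi)^{-2}\bS(\kappa,0)\,d\kappa$, and \eqref{IS} is the limit equation of \cite{BGS}.

For $a>0$ and $K\ge1$, let $W_{a,K}$ be the part of $W$ with $a<|\kappa|\le K$, and let $\psi_{a,K}$ be the corresponding solution of \eqref{IS}. Put
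\[
\Gamma_K^2=1+\int_{|\kappa|\le K}|\kappa|^2\,ds .
\]
We always have $\Gamma_K\le CK$. For \eqref{W} we have $\Gamma_K\le CK^{1-\alpha/2}$.

\begin{prop}\label{prop:IS}
On a bounded interval of $z\ge0$ we have $\|\psi_{a,K}(z)\|=\|F\|$ and
\begin{equation}\label{mom}
\EE\|\nabla_X\psi_{a,K}(z)\|^2+\EE\sup_z\|X\psi_{a,K}(z)\|^2\le C\Gamma_K^2,\qquad \EE\|\psi_{a,K}(z)\|_{H^j}^2\le C_jK^{2j}.
\end{equation}
The same holds if $dW_{a,K}$ is multiplied by a deterministic function of $z$ with values in $[0,1]$. As $a\to0$ and $K\to\infty$, $\psi_{a,K}$ converges to a weak solution $\psi$ of \eqref{IS}, and
\begin{equation}\label{trunc}
\EE\sup_z\|\psi-\psi_{a,K}\|^2\le C\Big(s(|\kappa|>K)+\Gamma_K^2\int_{|\kappa|\le a}|\kappa|^2\,ds\Big).
\end{equation}
\end{prop}
The proof is in Appendix \ref{ap:IS}. By the solution of \eqref{IS} we mean this limit.

\subsection{The wave in the travel time frame}
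Fix $\vartheta\in C_c^\infty(\RR^2;[0,1])$, equal to one for $|x|\le1$ and to zero for $|x|\ge2$. This window is wider than the beam by a factor $1/\delta$. The envelope of the Helmholtz solution in the travel time frame is
\begin{equation}\label{psieps}
\psi^\eps=\vartheta(x)\,e^{-ikz/h-ik\cZ^\eps(z)}\,U .
\end{equation}
Let $p\in C_c^\infty(\RR^2;[0,1])$ be supported in the open unit disk and equal to one near the origin. Put $\Pi=p(-ih\nabla_x/k)=p(-i\delta\nabla_X/k)$. This filter removes the evanescent and grazing plane waves, and it tends strongly to the identity on $L^2(dX)$. We measure errors in the norm
\[
\tn f=\|f\|_{L^2(\RR^2\times(0,Z))}+\sup_{0\le z\le Z}\|\Pi f(\cdot,z)\| .
\]
Finally, define
\begin{equation}\label{rate}
K_\eps=\eps^{-\min(2/3,\,2-\alpha)},\qquad K=\min\big(K_\eps,\max(1,l_o^{-1})\big),\qquad r_\eps=\eps K^{(3-\alpha)/2}+(\eps^2K)^{1-\alpha/2}.
\end{equation}

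\begin{theorem}\label{thm:main}
Let $\alpha\in(0,2)$ and $N>0$. There are $C$ and $\eps_0>0$ such that the following holds for all $\eps<\eps_0$ and all $0\le l_o<L_o\le\infty$. On an event $\cG$ of probability at least $1-\eps^N$, equation \eqref{helm} has a unique outgoing solution for every $k\in[k_-,k_+]$. With $\psi$ the solution of \eqref{IS} driven by \eqref{W},
\begin{equation}\label{main}
\sup_{k\in[k_-,k_+]}\Big(\EE\big[\mathbf 1_\cG\,\tn{\psi^\eps-\psi}^2\big]\Big)^{1/2}\le C\,|\log\eps|^2\,r_\eps .
\end{equation}
In all cases $r_\eps\le2\eps^{\alpha\min(1/3,\,1-\alpha/2)}$. For fixed $l_o>0$, $r_\eps=O(\eps^{\min(1,\,2-\alpha)})$.
\end{theorem}

For the Kolmogorov spectrum with no cutoffs, the error is $O(\eps^{5/18}|\log\eps|^2)$. The event $\cG$ does not depend on $k$, so the square of \eqref{main} can be integrated over the band to treat pulses.

\subsection{Three estimates for the Helmholtz operator}
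Let $V_0\in C_c^1(B_R)$ be real and satisfy the nontrapping condition
\begin{equation}\label{nt}
h\|\nabla V_0\|_\infty\le c_0 ,
\end{equation}
where $c_0>0$ is a small constant depending on $R$, $k_\pm$ and $p$. Then $h|V_0|\le Rc_0\le1/2$. Define
\[
\cH_0=-h\Delta-k^2h^{-1}-k^2V_0,\qquad\Lambda=1+|\cH_0|,\qquad\|f\|_\cX=\|\Lambda^{1/2}f\| .
\]
As a set, $\cX$ is $H^1(\RR^3)$. Since $\|h\nabla f\|^2\le h\ip{\cH_0f}f+C\|f\|^2$, we have
\begin{equation}\label{emb}
\|f\|_{H^1_h}\le C\|f\|_\cX,\qquad\|f\|_{\cX^*}\le C\|f\|_{H_h^{-1}} .
\end{equation}
Let $\cR_0=(\cH_0-i0)^{-1}$ be the outgoing resolvent. It exists by the limiting absorption principle \cite{Ag}, and it gives the unique outgoing solution for compactly supported sources. Fix a real $\eta\in C_c^\infty(B_{R+5})$ equal to one on $B_{R+4}$.

\begin{prop}\label{prop:res}
Under \eqref{nt},
\begin{gather}
\|\Lambda\,\eta\cR_0\eta\|_{L^2\to L^2}+\|\eta\cR_0\eta\|_{\cX^*\to\cX}\le C,\label{res}\\
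\|f\|_{L^2(B)}^2\le C\ell\,\lo\,\|f\|_\cX^2\quad\text{for every ball $B$ of radius $\ell>0$},\label{loc}\\
\tn f+\tn{\vartheta f}\le C\min\big(\|\Lambda f\|,\ \lo^{1/2}\|f\|_\cX\big).\label{trace}
\end{gather}
\end{prop}

The next estimate says that the rough part of the medium is a small perturbation of $\cH_0$.

\begin{prop}\label{prop:rough}
Let $K\ge1$, and let $V_1$ be the part of \eqref{V} with $|(\kappa,\delta\lambda)|>K$. Let $V_0$ be deterministic and satisfy \eqref{nt}. For every $N$, with probability at least $1-\eps^N$,
\[
\sup_{k\in[k_-,k_+]}\|\rho V_1\|_{\cX\to\cX^*}\le C_N\,\lo\,K^{-\alpha/2}.
\]
\end{prop}

The last estimate describes the beam in a smooth medium, which need not be Gaussian. Let $v(X,z)$ be a real $C^2$ random function, defined on the same probability space as $W$. Put $V_0=\rho v$, $\varrho(z)=\rho(0,z)$, and
\[
U_0=\cR_0f_{\rm s},\qquad\cZ_0(z)=\frac12\int_0^zv(0,t)\,dt,\qquad D(X,z)=\int_0^z\varrho(t)\big[v(X,t)\,dt-dW_{a,K}(X,t)\big].
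\]

\begin{prop}\label{prop:beam}
Let $1\le K\le\delta^{-1/3}$, $M_0\le M\le1/\delta$ and $\sigma_0,\sigma_1,\sigma_2\in(0,1]$. Let $\cG$ be an event on which \eqref{nt} holds and
\[
\delta|v|\le\sigma_0,\qquad|\nabla_XD|\le\sigma_1,\qquad|\Delta_XD|+h|\partial_zv|\le\sigma_2\qquad\text{for }|X|\le2M,\ |z|\le R+2 .
\]
Then
\[
\Big(\EE\big[\mathbf 1_\cG\tn{\vartheta e^{-ikz/h-ik\cZ_0}U_0-\psi_{a,K}}^2\big]\Big)^{1/2}\le C\Big[(\sigma_1+M^{-1})\Gamma_K+\sigma_2+\lo^{1/2}(\sigma_0\Gamma_K+\delta K^2)\Big].
\]
\end{prop}
These propositions are proved in Appendices \ref{ap:res}, \ref{ap:rough} and \ref{ap:beam}.

\subsection{Proof of Theorem \ref{thm:main}}
Take $K$ as in \eqref{rate}, $a=\delta$ and $M=1/\delta$. Write $V=v+V_1$, where $v$ consists of the modes $|(\kappa,\delta\lambda)|\le K$. The fields $v$ and $V_1$ are independent.

At $K=K_\eps$ both terms of $r_\eps$ are at most $K_\eps^{-\alpha/2}$, and one of them equals it. Since $r_\eps$ increases with $K$, the last two assertions of the theorem follow. If $V_1\ne0$, then $K<l_o^{-1}$, so $K=K_\eps$ and $K^{-\alpha/2}\le r_\eps$. Put
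\[
b_1^2=\delta K^{1-\alpha}+\delta^{2-\alpha},\qquad b_2^2=\delta K^{3-\alpha}.
\]
Using $1\le K\le\delta^{-1/3}$, we get
\begin{equation}\label{small}
b_1\Gamma_K+b_2+\delta K^2\le Cr_\eps .
\end{equation}

\emph{Step 1: bounds on the smooth part.} Work in the region $|x|,|z|\le R+2$. Integrating the spectrum, and using $|e^{i\xi\cdot\vx}-1|\le C|\xi|$ where $\mathfrak p=1$, gives
\begin{equation}\label{var1}
\delta^2\,\EE v^2\le C\lo\,b_1^2,\qquad h^2\,\EE|\nabla v|^2\le Cb_2^2 .
\end{equation}
Let $S_K(r)$ be the radial profile of $\bS$, set to zero for $r>K$. For $j=1,2$,
\[
\nabla_X^jD=\int(i\kappa)^{\otimes j}e^{i\kappa\cdot X}\Big(\int_0^z\varrho(t)e^{i\lambda t}dt\Big)\Big[S_K(|(\kappa,\delta\lambda)|)^{1/2}-S_K(|\kappa|)^{1/2}\mathbf 1_{|\kappa|>\delta}\Big]\cN(d\kappa,d\lambda).
\]
The inner integral is $O((1+\lambda^2)^{-1/2})$. The square of the bracket is at most
\[
S_K(|\kappa|)\mathbf 1_{|\kappa|\le\delta}+|dS_K|\big([\,|\kappa|,|(\kappa,\delta\lambda)|\,]\big),
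\]
where $|dS_K|$ is the variation measure of $S_K$. The set of $\kappa$ for which this interval contains a given $r$ has area $\pi\min(r^2,\delta^2\lambda^2)$. Also $\int\min(r^2,\delta^2\lambda^2)(1+\lambda^2)^{-1}d\lambda\le4r\min(r,\delta)$. Hence
\[
\EE|\nabla_X^jD|^2\le C\delta^{2j-\alpha}+C\int r^{2j+1}\min(r,\delta)\,|dS_K|(r).
\]
The measure $|dS_K|$ has a density at most $Cr^{-3-\alpha}$ on $(0,K)$, and at most two atoms, of mass $\chi_\alpha r^{-2-\alpha}$, at points $r\le K$. Therefore
\begin{equation}\label{var2}
\EE|\nabla_XD|^2\le C\lo\,b_1^2,\qquad\EE|\nabla_X^2D|^2\le Cb_2^2 .
\end{equation}

We use the following consequence of the Dudley and Borell inequalities \cite{AT}. Suppose that a centered Gaussian field $Y$ on a box of side at most $\eps^{-C}$ satisfies $\EE Y^2\le b^2$, with $b\ge\eps^C$, and $\EE|Y(y)-Y(y')|^2\le\eps^{-C}|y-y'|$. Then $\sup|Y|\le C_N\lo^{1/2}b$ with probability at least $1-\eps^N$, for every $N$. The fields in \eqref{var1} and \eqref{var2} are of this kind, since they are built from band-limited fields and Brownian motions. So, outside an event of probability $\eps^{N+1}$, the hypotheses of Proposition \ref{prop:beam} hold with
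\begin{equation}\label{sig}
\sigma_0=\sigma_1=C\lo\,b_1,\qquad\sigma_2=C\lo\,b_2 .
\end{equation}
This includes \eqref{nt}, because $h|\nabla(\rho v)|\le C(\sigma_2+\delta\sigma_0)\to0$.

\emph{Step 2: the smooth medium.} On this event, Proposition \ref{prop:beam} and \eqref{small} bound the root mean square of $\tn{\vartheta e^{-ikz/h-ik\cZ_0}U_0-\psi_{a,K}}$ by $C\lo^{3/2}r_\eps$. By \eqref{trunc} and \eqref{Zhi},
\[
\EE\sup_z\|\psi-\psi_{a,K}\|^2+\EE\sup_z|\cZ^\eps-\cZ_0|^2\le C\big(K^{-\alpha}\mathbf 1_{K<1/l_o}+(\delta K)^{2-\alpha}\big)\le Cr_\eps^2 .
\]
Multiplication by a function of $z$ of modulus one preserves $\tn\cdot$. So it remains to solve \eqref{helm} and to prove $\tn{\vartheta(U-U_0)}\le C\lo^2r_\eps$.

\emph{Step 3: the rough part.} If $V_1=0$, then $U=U_0$. Otherwise, apply Proposition \ref{prop:rough} conditionally on $v$, and let $\cG$ be the intersection of the two good events. By \eqref{res}, the operator $T=k^2\eta\cR_0\eta\,\rho V_1$ has norm at most $C\lo r_\eps\le1/2$ on $\cX$. A function $U$ is an outgoing solution if and only if $U=U_0+k^2\cR_0(\rho V_1U)$. This equation determines $U$ from $\eta U$, and it reduces to $\eta U=\eta U_0+T\eta U$. So there is exactly one outgoing solution, and
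\[
\|\eta(U-U_0)\|_\cX\le C\lo\,r_\eps\|f_{\rm s}\|_{\cX^*}.
\]
We have $\|(1-\Pi)F\|\le C\delta=Ch^{1/2}$ and $\|f(\cdot,0)\|\le Ch^{-1/2}\|f\|_{H^1_h}$. With \eqref{trace} and \eqref{emb}, this gives
\[
|\ip F{f(\cdot,0)}|\le\|F\|\,\|\Pi f(\cdot,0)\|+\|(1-\Pi)F\|\,\|f(\cdot,0)\|\le C\lo^{1/2}\|f\|_\cX .
\]
Thus $\|f_{\rm s}\|_{\cX^*}\le C\lo^{1/2}$. A second use of \eqref{trace} yields $\tn{\vartheta(U-U_0)}\le C\lo^2r_\eps$. \qed

\section{Applications of the analysis}\label{sec:app}
\subsection{Independence of the travel time and the wave}
The statistics of the field in the laboratory frame involve the joint law of the travel time and the envelope. The two limits are stated separately in \cite{BGS}. We set $\psi^\eps=0$ outside $\cG$.

\begin{prop}
Suppose that $l_o\to l_*<\infty$, $L_o\to L_*\in(l_*,\infty]$ and $\delta L_o\to\mathcal L$. Let $\psi_*$ solve \eqref{IS} with the scales $l_*$ and $L_*$. Then $(\eps^\alpha\cZ^\eps,\Pi\psi^\eps)$ converges in law to $(\cB,\psi_*)$ in $C([0,Z])\times C([0,Z];L^2(dk\,dX))$, with $\cB$ and $\psi_*$ independent.
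\end{prop}
\begin{proof}
Construct $\psi_*$ from the same noise $\cN$. By \eqref{trunc}, $\psi$ is close to $\psi_{a,K}$, uniformly in $\eps$, when $K$ is large and $aK$ is small. The same holds for $\psi_*$ and $\psi_{*,a,K}$. For fixed $a$ and $K$, the fields $\psi_{a,K}$ and $\psi_{*,a,K}$ are driven by the modes of two annuli whose symmetric difference shrinks to a null set. By \eqref{comp}, applied to each annulus and their intersection, $\psi_{a,K}\to\psi_{*,a,K}$. Theorem \ref{thm:main} and the strong convergence of $\Pi$ now give $\Pi\psi^\eps\to\psi_*$ in probability.

The field $\psi_{*,a,K}$ depends only on the noise in $|\kappa|>a$. By \eqref{Zhi}, this region contributes $O(\eps^\alpha a^{-\alpha/2})$ to $\eps^\alpha\cZ^\eps$, and the rest of $\cZ^\eps$ is independent of $\psi_{*,a,K}$. So $(\eps^\alpha\cZ^\eps,\psi_{*,a,K})$ converges in law to an independent pair, by Proposition \ref{prop:tt}. Let $a\to0$ and $K\to\infty$.
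\end{proof}

\subsection{Optimality of the rate}
In the regime of \cite{BGS}, Theorem \ref{thm:main} gives the error $O(\eps|\log\eps|^2)$. The power of $\eps$ cannot be improved, because $\psi^\eps$ lacks the Brownian roughness of $\psi$ on range scales below $\eps^2$.

\begin{prop}\label{prop:opt}
Fix $\alpha\le1$, $0<l_o<L_o\le\infty$, $k$ and $F\ne0$. For any coupling of the medium with the solution $\psi$ of \eqref{IS},
\[
\PP\big(\|\psi^\eps-\psi\|_{L^2(\RR^2\times(0,Z))}\le\eps|\log\eps|^{-2}\big)\to0 .
\]
\end{prop}
\begin{proof}
For small $\eps$ we have $V=v$. By \eqref{sig}, $|V|\le C\lo/\eps$ in $B_R$ with probability tending to one. Work on the intersection of this event with $\cG$ and with the event in the statement. There $\|\psi^\eps\|_{L^2(\RR^2\times(0,Z))}\le C$. Put
\[
y(z)=\ip{\psi(z)}F,\qquad y^\eps(z)=\ip{\psi^\eps(z)}F,\qquad b=e^{ik\cZ^\eps}y^\eps .
\]
Testing \eqref{env} against $F$ gives $hb''+2ikb'=q$ on $(0,Z)$, with $\|q\|_{L^2(0,Z)}\le C\lo/\eps$. Hence
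\[
(hb'+2ikb)'=q,\qquad(he^{2ikz/h}b')'=e^{2ikz/h}q .
\]
If $t$ is a multiple of $\pi h/k$, these two identities give $|b(z+t)-b(z)|\le k^{-1}\int_z^{z+t}|q|$. Also $|\cZ^\eps(z+t)-\cZ^\eps(z)|\le Ct\lo/\eps$. It follows that
\[
\|y(\cdot+t)-y\|_{L^2(0,Z/2)}\le C\big(t\lo/\eps+\eps\lo^{-2}\big).
\]
Choose such a $t$ with $t\sim\eps^2\lo^{-3}$. Then $t^{-1}\|y(\cdot+t)-y\|_{L^2(0,Z/2)}^2\le C/\lo$.

For a continuous semimartingale, the last expression converges in probability to the quadratic variation as $t\to0$ \cite{RV}. For $y$ this limit is
\[
\frac{k^2}4\int_0^{Z/2}\!\!\int\big|\ip{(e^{i\kappa\cdot X}-1)\psi(z)}F\big|^2\,s(d\kappa)\,dz .
\]
The inner integral is continuous in $z$. It is positive at $z=0$, because $\int(1-\cos\kappa\cdot X)|F|^2\,dX>0$ for $\kappa\neq0$. So the limit is positive almost surely, and the probability of our event tends to zero.
\end{proof}

\subsection{Bounded non-Gaussian media}\label{sec:ng}
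Fix $\alpha\in(0,1)$, $l_o>0$ and $L_o=\infty$. Let $g$ be the Gaussian field with spectrum \eqref{psd}. Let $\mu=\fF(g)$, where $\fF$ and all its derivatives are bounded and $\EE\mu=0$. Now $V(X,z)=\eps^{-1}\mu(X,z/\delta)$, and $\cZ^\eps$ and $\psi^\eps$ are defined as before. The following lemma is proved in Appendix \ref{ap:clt}.

\begin{lemma}\label{lem:clt}
There is a symmetric measure $s$ on $\RR^2\setminus\{0\}$, with $\int|\kappa|^{2j}ds<\infty$ for all $j\ge1$, such that
\[
\Theta(X):=\int_\RR\big[{\rm Cov}_\mu(0,t)-{\rm Cov}_\mu(X,t)\big]dt=\int(1-\cos\kappa\cdot X)\,s(d\kappa).
\]
The field $Y^\eps(X,z)=\int_0^z[V(X,t)-V(0,t)]\,dt$ converges in law in $C(\RR;C^2_{\rm loc}(\RR^2))$ to the Brownian field $W$ associated with $s$.
\end{lemma}

\begin{theorem}\label{thm:ng}
The medium $\mu=\fF(g)$ can be coupled with $W$, for each $\eps$, so that $\int_{k_-}^{k_+}\tn{\psi^\eps-\psi}^2\,dk\to0$ in probability.
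\end{theorem}
\begin{proof}
By the Skorokhod representation theorem, we can realize $W$ and a copy of the medium for each $\eps$ on one probability space, so that $Y^\eps\to W$ in probability. Take $v=V$ in Proposition \ref{prop:beam}. The Gaussian bound of Step 1, applied to $\nabla g$, gives $\delta|v|+h|\nabla v|\le C\eps\lo$ for $|x|,|z|\le R+2$, with probability tending to one. In particular \eqref{nt} holds.

Fix $M$. Integrating by parts in $z$, we bound $\nabla_XD$ and $\Delta_XD$ on $|X|\le2M$ by a constant times the supremum over $|z|\le R+2$ of the $C^2$ norm of $Y^\eps-W_{a,K}$ on that disk. Since $s$ has all its moments, $W_{a,K}\to W$ in this norm in probability, and $\Gamma_K\le C$. So, if we take $a$ small, $K$ large and then $\eps$ small, the hypotheses of Proposition \ref{prop:beam} hold with $\sigma_0=C\eps\lo$ and $\sigma_1=\sigma_2=1/M$, on an event of probability as close to one as we wish. On this event the root mean square error is at most $C/M+o(1)$, uniformly in $k$. Use \eqref{trunc} and let $M\to\infty$.
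\end{proof}

\section{Summary}\label{sec:sum}
In the travel time frame, the It\^o-Schr\"odinger equation approximates the Helmholtz solution in a Gaussian power-law medium for all $\alpha\in(0,2)$ and all inner and outer scales. The limits of high frequency, vanishing inner scale and infinite outer scale may therefore be taken in any order or together. The travel time is asymptotically independent of the envelope.

Some questions remain. We have proved that the rate is optimal only for $\alpha\le1$ and fixed $l_o>0$. We do not claim that the uniform exponent $\alpha\min(1/3,1-\alpha/2)$ is sharp. The estimate that is uniform in $z$ uses the filter $\Pi$, and the unfiltered field is controlled in $L^2$ over the range. Our sources are smooth and band-limited, whereas the paraxial result of \cite{BGS} is stated in $L^2$ over all frequencies. For non-Gaussian media we need a fixed inner scale and obtain no rate.

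\appendix
\section{Proof of Proposition \ref{prop:IS}}\label{ap:IS}
Write $W_{a,K}=\sum_nw_n(X)\beta_n(z)$, with real $w_n$ and independent Brownian motions $\beta_n$. The sum $\sum w_n^2$ is bounded, and $\sum|\nabla_X^jw_n|^2=\int_{a<|\kappa|\le K}|\kappa|^{2j}ds$ for $j\ge1$. So the It\^o form of \eqref{IS} has bounded linear coefficients on every weighted Sobolev space of the form $\{f:X^\beta\partial^{\beta'}f\in L^2,\ |\beta|+|\beta'|\le j\}$, and the free group acts continuously on these spaces. It has a unique solution in each of them \cite{DZ}; see also \cite{DP}. This justifies the uses of It\^o's formula below. In particular the $L^2$ norm is conserved.

Let $\varrho(z)\in[0,1]$ multiply the noise. It\^o's formula shows that $m(\kappa,z)=\EE|\widehat\psi_{a,K}(\kappa,z)|^2$ solves
\[
\partial_zm(\kappa)=\frac{k^2\varrho^2}4\int_{a<|q|\le K}[m(\kappa-q)-m(\kappa)]\,s(dq).
\]
Integrating against $|\kappa|^2$ and using the symmetry of $s$ gives the gradient bound in \eqref{mom}. For $\omega(\kappa)=(K^2+|\kappa|^2)^j$ and $|q|\le K$, we have
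\[
\omega(\kappa+q)+\omega(\kappa-q)-2\omega(\kappa)\le C_j|q|^2K^{-2}\omega(\kappa).
\]
Since $\Gamma_K\le CK$, Gronwall's lemma gives the $H^j$ bound. The noise is real, so $\partial_z\|X\psi_{a,K}\|^2\le2k^{-1}\|X\psi_{a,K}\|\,\|\nabla_X\psi_{a,K}\|$ pathwise. This gives the weighted bound.

Next let $\psi_1$ and $\psi_2$ be driven by the modes of two annuli $A_1\subset A_2$. Let $w_n$, $\beta_n$ now describe the modes in $A_2\setminus A_1$, and put $b=\sum w_n^2=\int_{A_2\setminus A_1}|e^{i\kappa\cdot X}-1|^2ds$. Since $\|\psi_2-\psi_1\|^2=2\|F\|^2-2\re\ip{\psi_2}{\psi_1}$, It\^o's formula gives
\[
d\|\psi_2-\psi_1\|^2=\frac{k^2}4\re\ip{b\psi_2}{\psi_1}\,dz+k\sum_n\im\ip{\psi_2-\psi_1}{w_n\psi_1}\,d\beta_n .
\]
The martingale has quadratic variation at most $k^2\int\|\psi_2-\psi_1\|^2\|b^{1/2}\psi_1\|^2dz$. The Burkholder-Davis-Gundy and Young inequalities yield
\begin{equation}\label{comp}
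\EE\sup_z\|\psi_2-\psi_1\|^2\le C\int\EE\big(\|b^{1/2}\psi_1\|^2+\|b^{1/2}\psi_2\|^2\big)dz .
\end{equation}
First lower $a$ with $K$ fixed. Then $b\le|X|^2\int_{|\kappa|\le a}|\kappa|^2ds$, and we use \eqref{mom}. Then raise $K$, for which $b\le4s(|\kappa|>K)$. This bounds $\EE\sup_z\|\psi_{a',K'}-\psi_{a,K}\|^2$ by the right side of \eqref{trunc}, for all $a'\le a$ and $K'\ge K$. That bound is small if we choose $K$ large and then $a$ small. So the family is Cauchy, and \eqref{trunc} follows. Finally $\int|e^{i\kappa\cdot X}-1|^2ds\le C(1+|X|^2)$, so we can pass to the limit in the It\^o equation tested against any Schwartz function. \qed

\section{Proof of Proposition \ref{prop:res}}\label{ap:res}
\emph{The Morawetz inequality.} Let $B$ be the ball of center $\vy$ and radius $\ell$, and let $2B$ be its double. Put $\phi=(\ell^2+|\vx-\vy|^2)^{1/2}$ and $A=h(\nabla\phi\cdot\nabla+\frac12\Delta\phi)$. Then
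\[
|\nabla\phi|\le1,\qquad0\le\Delta\phi\le3/\phi,\qquad\nabla^2\phi\ge\ell^2\phi^{-3},\qquad\Delta^2\phi=-15\ell^4\phi^{-7}.
\]
Let $\zeta$ be a standard cutoff, equal to one on $B$ and supported in $2B$. For $f\in H^2$, integration by parts gives
\begin{align*}
\re\ip{\cH_0f}{Af}&=h^2\!\int\nabla^2\phi(\nabla f,\nabla\bar f)-\frac{h^2}4\!\int\Delta^2\phi\,|f|^2+\frac{hk^2}2\!\int\nabla\phi\cdot\nabla V_0\,|f|^2,\\
h\re\ip{\cH_0f}{\zeta^2f}&=\int\zeta^2|h\nabla f|^2-\frac{h^2}2\!\int\Delta(\zeta^2)|f|^2-k^2\!\int(1+hV_0)\zeta^2|f|^2 .
\end{align*}
The first identity controls $\ell^{-1}\|h\nabla f\|^2_{L^2(2B)}+h^2\ell^{-3}\|f\|^2_{L^2(2B)}$. Inserting this in the second, we get
\begin{equation}\label{mor}
\ell^{-1}\|f\|_{H^1_h(B)}^2\le C\Big(|\re\ip{\cH_0f}{Af}|+h\ell^{-1}|\re\ip{\cH_0f}{\zeta^2f}|+h\!\int|\nabla V_0||f|^2\Big).
\end{equation}
Hardy's inequality $\|f/|\vx-\vy|\|\le2\|\nabla f\|$ gives $\|Af\|+h\ell^{-1}\|\zeta^2f\|\le8\|h\nabla f\|$. Hence
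\begin{equation}\label{mor2}
\ell^{-1}\|f\|_{L^2(B)}^2\le C\|\Lambda f\|\,\|f\|_{H^1_h}.
\end{equation}

\emph{Proof of \eqref{res}.} Take $B=B_{R+5}$ and $g\in L^2(B)$. Let $f=(\cH_0-i\tau)^{-1}g$, with $0<\tau\le1$. The imaginary and real parts of $\ip gf$ give
\[
\tau\|f\|^2\le|\ip gf|,\qquad\|h\nabla f\|^2\le h|\ip gf|+C\|f\|^2 .
\]
So $\tau|\ip f{Af}|\le C|\ip gf|$. Also $\re\ip{i\tau f}{\zeta^2f}=0$. Substituting $\cH_0f=g+i\tau f$ in \eqref{mor}, we obtain
\[
\|f\|_{H^1_h(B)}^2\le C\|g\|\,\|f\|_{H^1_h(B)}+Cc_0\|f\|_{L^2(B)}^2 .
\]
For small $c_0$ the last term is absorbed. Letting $\tau\to0$ gives $\|\cR_0g\|_{H^1_h(B)}\le C\|g\|$.

Let $Q=\eta\cR_0\eta$. Then $\cH_0Q=\eta^2-(2h\nabla\eta\cdot\nabla+h\Delta\eta)\cR_0\eta$, so $\|\Lambda Q\|\le C$. The operator $\cH_0$ is real, so $Q^*$ is the complex conjugate of $Q$, and $\|Q\Lambda\|\le C$ as well. Interpolation gives $\|\Lambda^{1/2}Q\Lambda^{1/2}\|\le C$.

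\emph{A flux inequality.} Let $u=\Pi f$. The Schur test gives $\|[\Pi,V_0]\|\le Ch\|\nabla V_0\|_\infty$, so $\|\cH_0u\|\le C\|\Lambda f\|$. With norms and integrals taken in the plane at range $z$, put
\[
\mathcal E(z)=\|h\partial_zu\|^2-\|h\nabla_xu\|^2+k^2\!\int(1+hV_0)|u|^2 .
\]
Since $p$ is supported in the open unit disk, $\mathcal E(z)\ge c\|u(\cdot,z)\|^2$ with $c>0$, provided $c_0$ is small. Moreover
\[
\mathcal E'=-2\re\ip{\cH_0u}{h\partial_zu}+k^2h\!\int\partial_zV_0\,|u|^2 .
\]
Integrating from $-\infty$ gives
\begin{equation}\label{flux}
\sup_z\|\Pi f(\cdot,z)\|^2\le C\|\Lambda f\|\,\|f\|_{H^1_h}.
\end{equation}

\emph{Proof of \eqref{loc} and \eqref{trace}.} Decompose $f=\sum_jf_j+f_\infty$ according to the spectrum of $\Lambda$. The $O(\lo)$ pieces $f_j$ correspond to $2^j\le\Lambda<2^{j+1}$ with $2^j\le1/h$, and $f_\infty$ is the rest. We have $\|h\nabla f_j\|\le C\|f_j\|$. So for $f_j$ the right sides of \eqref{mor2} and \eqref{flux} are at most $C\|f_j\|_\cX^2$. Summing with the Cauchy-Schwarz inequality costs a factor $\lo$.

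For the last piece, $\|f_\infty\|_{H^1_h}^2\le Ch\|f\|_\cX^2$. By Hardy's inequality and the fundamental theorem of calculus, both $\ell^{-1}\|f_\infty\|_{L^2(B)}^2$ and $\sup_z\|f_\infty(\cdot,z)\|^2$ are at most $2\|f_\infty\|\,\|\nabla f_\infty\|\le C\|f\|_\cX^2$. This proves \eqref{loc}. Together with \eqref{flux} it proves the bound on $\tn f$.

Finally, $\|[\cH_0,\vartheta]f\|\le C\|f\|_{H^1_h}$. So multiplication by $\vartheta$ is bounded for the norm $\|\Lambda\cdot\|$, and by interpolation also on $\cX$. \qed

\section{Proof of Proposition \ref{prop:rough}}\label{ap:rough}
We use the noncommutative Khintchine inequality \cite{LP,Bu}. If $A_j$ are self-adjoint operators in the Schatten class of order $2n$, and $\gamma_j$ are independent standard Gaussian variables, then
\begin{equation}\label{nck}
\EE\tr\Big(\sum\gamma_jA_j\Big)^{2n}\le(2n)^n\tr\Big(\sum A_j^2\Big)^n .
\end{equation}

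Fix $k$ and put $J=\Lambda^{-1/2}$. The dual form of \eqref{loc} is $\|J\mathbf 1_B\|^2\le C\ell\,\lo$. We first show that
\begin{equation}\label{avg}
\int_{|\xi|\le t}\|Je^{i\xi\cdot\vx}w\|^2\,d\xi\le C\lo\,t^2\|w\|^2\qquad\text{for all }t>0,\ w\in L^2 .
\end{equation}
Let $\phi$ be the indicator function of the ball $B_{1/t}$. Then $|\widehat\phi(\xi)|\ge ct^{-3}$ for $|\xi|\le t$. By Plancherel's formula for $L^2$-valued functions of $\vy$,
\[
\int|\widehat\phi(\xi)|^2\|Je^{i\xi\cdot\vx}w\|^2\frac{d\xi}{(2\pi)^3}=\int\|J\phi(\cdot-\vy)w\|^2\,d\vy\le C\lo\,t^{-1}\int\|\phi(\cdot-\vy)w\|^2d\vy=C\lo\,t^{-4}\|w\|^2 .
\]
This proves \eqref{avg}.

Suppose first that $l_o>0$. Expand $V_1=\sum\gamma_je_j$ with real bounded functions $e_j$, and put $A_j=J\rho e_jJ$. Let $w=\rho Jf$. By Parseval's identity, \eqref{macro}, and \eqref{avg} on dyadic shells,
\[
\sum_j\|A_jf\|^2\le C\delta^{-\alpha}\int_{|\xi|>K/\delta}|\xi|^{-2-\alpha}\|Je^{i\xi\cdot\vx}w\|^2\,d\xi\le C\lo K^{-\alpha}\|w\|^2 .
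\]
That is, $\sum A_j^2\le b^2J\rho^2J$ with $b^2=C\lo K^{-\alpha}$. We have $0\le J\rho^2J\le1$ and $\|(1-h^2\Delta)J^2\|\le C$. So for $n\ge2$,
\[
\tr(J\rho^2J)^n\le\|\rho J^2\rho\|_{\rm HS}^2\le C\|\rho(1-h^2\Delta)^{-1}\|_{\rm HS}^2\le Ch^{-3}.
\]
Now \eqref{nck} gives
\begin{equation}\label{opmom}
\EE\|J\rho V_1J\|^{2n}\le Ch^{-3}(2nb^2)^n .
\end{equation}
This bound is uniform in $l_o$ and tends to zero as $K\to\infty$. Applied to the tails of the spectrum, it shows that $J\rho V_1J$ converges in operator norm, in $L^{2n}(\PP)$, as $l_o\to0$. The limit defines the multiplication $\rho V_1:H^1\to H^{-1}$ for $l_o=0$, and it satisfies \eqref{opmom}.

By Markov's inequality, $\|J\rho V_1J\|\le e\sqrt{2n}\,b$ outside an event of probability $Ch^{-3}e^{-2n}$. Take $n=\lceil(N+17)\lo\rceil$, and take a union bound over $O(1/h)$ values of $k$ with spacing $h$. If $|k-k'|\le h$, the operators $\cH_0$ at $k$ and $k'$ differ by $O(1)$ in norm. The norms $\|\Lambda\cdot\|$ at $k$ and $k'$ are then uniformly equivalent, and by interpolation so are the norms $\|\cdot\|_\cX$. The bound thus extends to the whole band. \qed

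\section{Proof of Proposition \ref{prop:beam}}\label{ap:beam}
All estimates are made on $\cG$. We write $Y\lesssim b$ if $\EE[\mathbf 1_\cG Y^2]\le Cb^2$.

\emph{The approximate solution.} For $z\ge0$ put
\[
\Phi=\int_0^z\varrho v\,dt,\qquad\widetilde W=\int_0^z\varrho\,dW_{a,K},\qquad G=\frac k2(\Phi-\widetilde W)=\frac k2D .
\]
Let $\widetilde\psi$ solve \eqref{IS} with the noise $\widetilde W$. It satisfies \eqref{mom}, and it equals $\psi_{a,K}$ for $z\le Z$. By the Stratonovich chain rule, $e^{-ik\widetilde W/2}\widetilde\psi$ is continuously differentiable in $z$, with derivative
\[
g=\frac i{2k}e^{-ik\widetilde W/2}\Delta_X\widetilde\psi .
\]
Define $\varphi_+=e^{iG}\widetilde\psi$. Then
\begin{align}
(2ik\partial_z+\Delta_X+k^2\varrho v)\varphi_+&=e^{iG}\big[2i\nabla_XG\cdot\nabla_X\widetilde\psi+(i\Delta_XG-|\nabla_XG|^2)\widetilde\psi\big],\label{d1}\\
h\partial_z^2\varphi_+&=h\Big[\frac{ik}2\partial_z(\varrho v)-\frac{k^2}4\varrho^2v^2\Big]\varphi_++ikh\varrho v\,e^{ik\Phi/2}g+he^{ik\Phi/2}\partial_zg .\label{d2}
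\end{align}
The source also radiates into $z<0$. Define $\varphi_-$ in the same way from $\varrho(-z)$, $v(X,-z)$ and the Brownian field $-W_{a,K}(X,-z)$. The role of $D$ is then played by $-D(X,-z)$, so all the estimates below also hold for $\varphi_-$.

Let $\zeta$ be smooth, equal to one for $z\le R+1$ and to zero for $z\ge R+2$. Put $\vartheta_M=\vartheta(X/M)$ and
\[
U_{\rm a}=\vartheta_M\,\zeta(|z|)\,e^{ik|z|/h}\varphi_\pm(X,|z|)\qquad\text{for }\pm z\ge0 .
\]
This function is supported in $B_{R+4}$ and is continuous across $z=0$, where it equals $F$. By \eqref{env},
\[
\cH_0U_{\rm a}=f_{\rm s}+r_1+r_2+r_{\rm out}.
\]
Here $r_{\rm out}$ collects the terms with a derivative on $\zeta$. The term $r_2$ contains the last term of \eqref{d2}, for both beams, and the surface term $-h(\partial_z\varphi_++\partial_z\varphi_-)|_{z=0}\,\delta_0$. The remaining terms form $r_1$.

\emph{The term $r_1$.} By \eqref{mom}, the right side of \eqref{d1} contributes $\lesssim\sigma_1\Gamma_K+\sigma_2$. The first two terms of \eqref{d2} contribute $\lesssim\sigma_2+\sigma_0+\delta K^2$. The commutator $[\Delta_X,\vartheta_M]\varphi_+$ contributes $\lesssim\Gamma_K/M$. Since $|\rho-\varrho|\le C\delta|X|$, the term $k^2(\rho-\varrho)v\varphi_+$ contributes $\lesssim\sigma_0\Gamma_K$. Altogether,
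\begin{equation}\label{r1}
\|r_1\|\lesssim(\sigma_0+\sigma_1+M^{-1})\Gamma_K+\sigma_2+\delta K^2 .
\end{equation}

\emph{The term $r_2$.} We have $\partial_z\varphi_\pm|_{z=0}=\frac{ik}2vF+\frac i{2k}\Delta_XF$ and $\|f(X)\delta_0\|_{H_h^{-1}}\le h^{-1/2}\|f\|$. So the surface term has $H_h^{-1}$ norm at most $C(\sigma_0+\delta)$.

In the notation of Appendix \ref{ap:IS}, It\^o's formula gives
\[
dg=\frac i{2k}e^{-ik\widetilde W/2}\Big\{\Big(\frac i{2k}\Delta_X^2-\frac{k^2\varrho^2}4\sum|\nabla_Xw_n|^2\Big)\widetilde\psi\,dz+\frac{ik\varrho}2\sum[\Delta_X,w_n]\widetilde\psi\,d\beta_n\Big\}.
\]
By \eqref{mom}, the drift has mean square norm $O(K^8)$, and the martingale part $\mathcal M$ satisfies $\EE\|\mathcal M(R+2)\|^2\le CK^4$. Extend $g$ by constants outside $[0,R+2]$. Let $\mathcal Y=L^2(dX;H_h^{-1}(\RR_z))$, whose norm dominates that of $H_h^{-1}(\RR^3)$. The It\^o isometry gives
\[
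\EE\|\partial_z\mathcal M\|_{\mathcal Y}^2=\int\EE\Big\|\int e^{-i\lambda z}d\mathcal M\Big\|^2\frac{d\lambda}{2\pi(1+h^2\lambda^2)}=\frac1{2h}\EE\|\mathcal M(R+2)\|^2 .
\]
In $r_2$, the distribution $h\partial_zg$ is multiplied by $m=\vartheta_M\zeta e^{ikz/h+ik\Phi/2}$, which we extend to $z<0$ by its value at $z=0$. On $\cG$ we have $|m|+|h\partial_zm|\le C$. So multiplication by $m$ is bounded on $\mathcal Y$, path by path. Since $\delta K^2\le1$,
\begin{equation}\label{r2}
\|r_2\|_{H_h^{-1}}\lesssim\sigma_0+\delta+hK^4+h^{1/2}K^2\le\sigma_0+3\delta K^2 .
\end{equation}

\emph{The term $r_{\rm out}$.} This term is not small, but it radiates away from the medium. Let $w$ be the convolution of $r_{\rm out}$ with the free outgoing kernel $e^{ik|\vx|/h}/(4\pi h|\vx|)$. The forward part of $r_{\rm out}$ has the form $e^{ikz/h}\mathfrak a$, with $\mathfrak a$ supported in $|x|\le2$, $R+1\le z\le R+2$. In this slab $G$ does not depend on $z$, and $\widetilde\psi$ evolves freely. So $\|\partial_z^j\mathfrak a\|\le C\|\widetilde\psi(R)\|_{H^{12}}$ for $j\le5$.

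Let $|x|\le R+2$ and $|z|\le R$. For $\vy$ in the support of $\mathfrak a$ we have $|\vx-\vy|\ge1$, and the phase $|\vx-\vy|+y_3$ has $y_3$-derivative at least one. Five integrations by parts in $y_3$ bound the forward part of $w(\vx)$ by
\[
Ch^4\sum_{j\le5}\int|\partial_z^j\mathfrak a|\,d\vy\le Ch^4\delta\,\|\widetilde\psi(R)\|_{H^{12}} .
\]
The backward part is symmetric. Since $K^{12}\le h^{-2}$, we obtain
\begin{equation}\label{w}
\sup_{|z|\le R}\|w(\cdot,z)\|_{L^2(|X|\le(R+2)/\delta)}\lesssim h^2,\qquad\|V_0w\|\lesssim h .
\end{equation}

\emph{Conclusion.} The function $E=U_0-U_{\rm a}+w$ is outgoing, and $\cH_0E=-r_1-r_2-k^2V_0w$. The right side is supported where $\eta=1$. By \eqref{res}, \eqref{trace} and \eqref{emb},
\[
\tn{\vartheta E}\le C\big(\|r_1\|+\|V_0w\|+\lo^{1/2}\|r_2\|_{H_h^{-1}}\big).
\]
For $0\le z\le Z$ we have $k\cZ_0(z)=G(0,z)$, because $\widetilde W(0,z)=0$. Therefore
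\[
\big|\vartheta e^{-ikz/h-ik\cZ_0}U_{\rm a}-\psi_{a,K}\big|=\big|\vartheta\vartheta_Me^{i[G(X,z)-G(0,z)]}-1\big|\,|\psi_{a,K}|\le C(\sigma_1+M^{-1})|X|\,|\psi_{a,K}| .
\]
Combining these two bounds with \eqref{mom}, \eqref{r1}, \eqref{r2} and \eqref{w} proves the proposition. \qed

\section{Proof of Lemma \ref{lem:clt}}\label{ap:clt}
The covariance of $g$ is $r(\vy)=\frac{\chi_\alpha}{2\pi^2}\int_0^{1/l_o}q^{-\alpha}\,{\rm sinc}(q|\vy|)\,dq$. For $n\ge1$, the $n$th derivative of ${\rm sinc}(q\sqrt u)$ in $u$ is $O(q^{2n}(1+q^2u)^{-1})$. Hence
\begin{equation}\label{dec}
|\partial_X^\beta r(X,t)|\le C_\beta(1+|X|)^{|\beta|}(1+|X|^2+t^2)^{-1},\qquad|\beta|\ge1 .
\end{equation}
By Gaussian integration by parts, ${\rm Cov}_\mu$ is a function of $r$ with bounded derivatives of all orders. So $\Theta$ is smooth and $\nabla\Theta$ is bounded. The covariance of $Y^\eps$ converges to $\min(z,z')[\Theta(X)+\Theta(X')-\Theta(X-X')]$ for $z,z'\ge0$, to the same expression in $|z|,|z'|$ for $z,z'\le0$, and to zero for opposite signs. In particular $\Theta$ is conditionally negative definite, and the L\'evy-Khintchine formula gives $s$. There is no quadratic part, because $\Theta$ grows at most linearly. The smoothness of $\Theta$ gives the moments of $s$.

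Since $Y^\eps(0,z)=0$, it suffices to prove the convergence of $\nabla_XY^\eps$. We use the Malliavin calculus arguments of \cite{NO} and \cite{NN}. Write $g(\vy)=I(e_{\vy})$ for an isonormal process $I$. Let $\mathsf D$ be the Malliavin derivative and $\mathsf D^*$ its adjoint. For a transverse derivative $\partial_j$ we have $\ip{e_{\vy}}{\partial_je_{\vy}}=0$, and therefore
\[
\partial_jY^\eps(X,z)=\mathsf D^*u,\qquad u=\eps\int_0^{z/\eps^2}\fF'(g(X,t))\,\partial_je_{X,t}\,dt .
\]

Every $X$-derivative of $u$ is a finite sum of integrals of vectors $\partial_X^\beta e_{X,t}$ with $|\beta|\ge1$. Their coefficients, and the Malliavin derivatives of these coefficients, have bounded moments of all orders. Meyer's inequality \cite{Nu} states that $\|\mathsf D^*u\|_{L^4}\le C(\|u\|_{L^4}+\|\mathsf Du\|_{L^4})$. With \eqref{dec}, it shows that the increment between $z$ and $z'$ of any $X$-derivative of $Y^\eps$ has fourth moment at most $C|z-z'|^2$. Kolmogorov's criterion and the Sobolev embedding give tightness.

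Now let $Y=\mathsf D^*u$ be a finite linear combination of values of $\nabla_XY^\eps$. Then $\ip{\mathsf DY}u$ is a finite sum of terms $\eps^2\iint\Xi(t,t'-t)\,dt\,dt'$, over products of intervals of length $O(\eps^{-2})$. For each $\tau$ the process $\Xi(\cdot,\tau)$ is stationary and ergodic, and $\EE|\Xi(t,\tau)|\le C(1+\tau^2)^{-1}$ by \eqref{dec}. By the ergodic theorem, $\ip{\mathsf DY}u$ converges in $L^1$ to the constant $c=\lim\EE Y^2$. The identity
\[
\frac d{d\theta}\EE e^{i\theta Y}=-\theta\,\EE\big[e^{i\theta Y}\ip{\mathsf DY}u\big]
\]
then gives $\EE e^{i\theta Y}\to e^{-c\theta^2/2}$. So every limit is Gaussian, with the covariance of $W$. \qed

\begin{thebibliography}{99}
\bibitem{AT} R.~J. Adler and J.~E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.
\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa, 2 (1975), pp.~151--218.
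\bibitem{BCF} F. Bailly, J.-F. Clouet, and J.-P. Fouque, \emph{Parabolic and Gaussian white noise approximation for wave propagation in random media}, SIAM J. Appl. Math., 56 (1996), pp.~1445--1470.
\bibitem{BN} G. Bal and A. Nair, \emph{Long distance propagation of wave beams in paraxial regime}, arXiv:2409.09514.
\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem{BGS} L. Borcea, J. Garnier, and K. S{\o}lna, \emph{Paraxial wave propagation in random media with long-range correlations}, SIAM J. Appl. Math., 83 (2023), pp.~25--51.
\bibitem{Bo} J. Bourgain, \emph{On random Schr\"odinger operators on $\mathbb Z^2$}, Discrete Contin. Dyn. Syst., 8 (2002), pp.~1--15.
\bibitem{Bu} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann., 319 (2001), pp.~1--16.
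\bibitem{CM} J.-C. Cuenin and K. Merz, \emph{Lieb-Thirring-type inequalities for random Schr\"odinger operators with complex potentials}, arXiv:2308.08889.
\bibitem{DZ} G. Da Prato and J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, Cambridge University Press, 1992.
\bibitem{DP} D. Dawson and G. Papanicolaou, \emph{A random wave process}, Appl. Math. Optim., 12 (1984), pp.~97--114.
\bibitem{Doss} H. Doss, \emph{Liens entre \'equations diff\'erentielles stochastiques et ordinaires}, Ann. Inst. H. Poincar\'e Sect. B, 13 (1977), pp.~99--125.
\bibitem{FS} A. Fannjiang and K. S{\o}lna, \emph{Scaling limits for beam wave propagation in atmospheric turbulence}, Stoch. Dyn., 4 (2004); arXiv:math-ph/0305024.
\bibitem{GS} J. Garnier and K. S{\o}lna, \emph{Coupled paraxial wave equations in random media in the white-noise regime}, Ann. Appl. Probab., 19 (2009), pp.~318--346.
\bibitem{GP} C. Gomez and O. Pinaud, \emph{Fractional white-noise limit and paraxial approximation for waves in random media}, Arch. Ration. Mech. Anal., 226 (2017), pp.~1061--1138.
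\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris, 303 (1986), pp.~289--292.
\bibitem{NN} I. Nourdin and D. Nualart, \emph{The functional Breuer-Major theorem}, Probab. Theory Related Fields, 176 (2020), pp.~203--218.
\bibitem{Nu} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{NO} D. Nualart and S. Ortiz-Latorre, \emph{Central limit theorems for multiple stochastic integrals and Malliavin calculus}, Stochastic Process. Appl., 118 (2008), pp.~614--628.
\bibitem{PV} B. Perthame and L. Vega, \emph{Morrey-Campanato estimates for Helmholtz equations}, J. Funct. Anal., 164 (1999), pp.~340--355.
\bibitem{RV} F. Russo and P. Vallois, \emph{The generalized covariation process and It\^o formula}, Stochastic Process. Appl., 59 (1995), pp.~81--104.
\bibitem{Su} H.~J. Sussmann, \emph{On the gap between deterministic and stochastic ordinary differential equations}, Ann. Probab., 6 (1978), pp.~19--41.
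\end{thebibliography}
\end{document}
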